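\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\XX{\mathbb{X}}\def\ZZ{\mathbb{Z}}\def\CC{\mathbb{C}}\def\RR{\mathbb{R}}
\def\kk{\mathbf{k}}\def\ii{\mathbf{i}}\def\hs{\mathfrak{h}}
\def\D{\mathcal{D}}\def\PP{\mathcal{P}}\def\A{\mathcal{A}}\def\HH{\mathcal{H}}
\def\wt{\widetilde}\def\udim{\underline{\dim}\,}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\pvd}{pvd}
\DeclareMathOperator{\QStab}{QStab}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tw}{tw}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

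\title{Complex Calabi--Yau dimensions and twisted periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength\parindent{0em}
\setlength{\parskip}{5pt}

\begin{abstract}
The double grading of an $\XX$-Calabi--Yau completion can be collapsed to any integral Calabi--Yau dimension. Ikeda and Qiu introduced $q$-stability conditions in order to allow a complex dimension $s$. They conjectured that, for a Dynkin quiver, these realize the almost Frobenius manifold $\hs_{\rm reg}/W$, with twisted periods as central charges. We prove this in all types $A$, $D$, $E$ and for every complex $s$ with $\re s>2$.

The proof rests on two further results. A $q$-stability condition with $\re s\ge2$ has, up to shift, at most one stable object for each positive root. Moreover, it can always be deformed in the direction of $s$.
\end{abstract}
\maketitle

\section{Introduction}

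\paragraph{\textbf{From $N$-reductions to complex dimensions}}
Let $A$ be a smooth, proper and connective dg algebra. Its $\XX$-Calabi--Yau completion $\Pi_\XX A$ is a differential bigraded (dbg for short) version of Keller's completion \cite{Ke}, due to Ikeda--Qiu \cite{IQ1}. Setting $\XX=N$ gives the $N$-Calabi--Yau completion, and Fan--Keller--Qiu \cite{FKQ} describe this reduction by means of dg orbit categories.

The second grading was introduced with a different specialization in mind. For a Dynkin quiver $Q$, the orbit space $\hs_{\rm reg}/W$ carries Dubrovin's \emph{twisted periods} \cite{Du}, which depend on a complex number $\nu$. For $\nu=(N-2)/2$, they are expected to be central charges on the $N$-Calabi--Yau category of $Q$. For general $\nu$ there is no reduced category. Ikeda and Qiu therefore work on $\pvd^\ZZ(\Pi_\XX\kk Q)$ itself, with \emph{$q$-stability conditions}: those on which $[\XX]$ acts as a given complex number $s$. Their conjecture, cf.~\cite[Section 1.2]{IQ1} and \cite[Section 10]{IQ2}, identifies the principal component $\QStab_s^\circ$ with the universal cover of $\hs_{\rm reg}$ for $\re s\ge2$. Our main result proves it on the open half-plane.

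\begin{theorem}\label{thm:main}
Let $Q$ be of type $A$, $D$ or $E$ and let $\re s>2$. There is a biholomorphism
\[\Phi_s\colon\wt{\hs}_{\rm reg}\longrightarrow\QStab_s^\circ,\]
equivariant for the braid group $\Br$, whose central charge is the twisted period map with parameter $\nu=(s-2)/2$. It depends holomorphically on $s$. In particular,
\[\QStab_s^\circ/\Br\cong\hs_{\rm reg}/W.\]
\end{theorem}

We work over an algebraically closed field of characteristic zero. We do not treat the non-real points of the line $\re s=2$, and we do not show that $\QStab_s$ is connected.

\paragraph{\textbf{Finiteness and deformation}}
Two difficulties appear once $s$ is not an integer. If $\re s$ is irrational, the phases of the stable objects are dense and no heart is periodic, so the finite tilting theory of \cite{QW} is unavailable. Furthermore, changing $s$ moves the phases or masses of the objects $E[b\XX]$ by unbounded amounts, so Bridgeland's deformation theorem does not apply. The next two theorems remove these obstacles.

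\begin{theorem}[Theorem~\ref{thm:roots}]\label{thm:B}
Fix a $q$-stability condition with $\re s\ge2$. The dimension vector of each stable object is a root. Two stable objects with the same root up to sign are shifts of each other.
\end{theorem}

\begin{theorem}[Theorem~\ref{thm:manifold}]
The $q$-stability conditions with $\re s>2$ form a complex manifold of dimension $n+1$, where $n$ is the rank. Local coordinates are given by $s$ and the central charge.
\end{theorem}

In \cite{IQ1}, deformation in $s$ is obtained for the $q$-stability conditions that are induced from a singly graded category.

\paragraph{\textbf{Earlier work and method}}
The case $s=2$ of the conjecture is due to Bridgeland \cite{B2} and Brav--Thomas \cite{BT}, and it is our starting point. Type $A$ was treated for integral $s$ in \cite{BQS,Ik} and for complex $s$ in \cite{IQ2}. Types $A$ and $D$ with $s=3$ are covered by \cite{BS}. Beyond rank two, these last proofs use flat surfaces, which are not available in type $E$.

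We prove Theorem~\ref{thm:B} by lifting objects to the deformed preprojective algebras of Crawley-Boevey--Holland \cite{CBH}. The idea of constraining objects by a deformation that kills the category is borrowed from Ritter's work on Lagrangians in ALE spaces \cite{Ri}. Theorem~\ref{thm:main} is then proved by a continuity argument in $s$. Closedness comes from an a priori estimate. Openness comes from the classical disc method of Hartogs, together with asymptotics in the charts of De Concini--Procesi \cite{DP}.

\subsection{Contents}
Section~\ref{sec:2} fixes notation. Section~\ref{sec:3} proves the finiteness theorem and Section~\ref{sec:4} develops the deformation theory. Section~\ref{sec:5} concerns twisted periods only. Section~\ref{sec:6} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:2}

\subsection{Notations and Terminology}
The field $\kk$ is algebraically closed of characteristic zero. A \emph{brick} is an object whose endomorphism algebra is $\kk$. We write $\ii=\sqrt{-1}$. The letters $c,C$ denote positive constants that may change from line to line.

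Let $Q$ be a Dynkin quiver with vertex set $I$ and rank $n\geq2$; rank one is immediate. Let $\Delta$ be the root system, with $(\alpha,\alpha)=2$, simple roots $a_i$, Weyl group $W$ and Coxeter number $h$. Put $m=|\Delta^+|$. Roots are linear forms on the complex Cartan algebra $\hs$, and their kernels are the \emph{mirrors}.

Let $U=\hs_{\rm reg}$ be the complement of the mirrors and $\wt U$ its universal cover. We lift the real chamber $\mathsf C=\{a_i>0\}$ to $\wt U$. The braid group $\Br=\pi_1(U/W)$ acts on $\wt U$, and its generator $\beta_i$ is the positive half-turn around the wall $a_i=0$. The group $\CC$ acts by lifting $x\mapsto e^zx$. We put $G=\Br\times\CC$.

\subsection{The $\XX$-Calabi--Yau category}
By \cite{Ke,IQ1}, we may take for $\Pi=\Pi_\XX\kk Q$ the path algebra on the arrows $a$ of $Q$ in degree $0$, reverse arrows $a^*$ in degree $2-\XX$, and loops $t_i$ in degree $1-\XX$, with $dt_i=e_i\sum_a[a,a^*]e_i$. Let $\D=\pvd^\ZZ(\Pi)$.

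A \emph{shift} is a functor $[\delta]$ with $\delta\in\ZZ\oplus\ZZ\XX$. We write $\Hom^\delta(E,F)=\Hom(E,F[\delta])$. The sum $\Hom^\bullet(E,F)$ over all $\delta$ is finite-dimensional, and $\Hom^\delta(E,F)$ is dual to $\Hom^{\XX-\delta}(F,E)$. The \emph{dimension vector} of $E$ is
\[\udim E=\sum_{i,a,b}(-1)^a\dim H^{a+b\XX}(Ee_i)\,a_i\in\ZZ\Delta .\]

The category $\D$ is generated by the simple modules $S_i$, which are $\XX$-spherical. It does not depend on the orientation, so we choose a bipartite one, $I=I_0\sqcup I_1$. For adjacent $i\in I_0$ and $j\in I_1$, the spaces $\Hom^\bullet(S_i,S_j)$ and $\Hom^\bullet(S_j,S_i)$ are lines in degrees $1$ and $\XX-1$. Distinct non-adjacent simples are orthogonal.

The braid group acts with $\beta_i$ the twist $\tw_i$ along $S_i$, cf.~\cite{ST}, so that $\tw_iS_i=S_i[1-\XX]$. Reducing to $\XX=2$ and applying \cite{BT}, we see that
\begin{equation}\label{eq:faithful}
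\text{if $g\in\Br$ and $gS_i\cong S_i$ for all $i$, then $g=1$.}
\end{equation}

\subsection{$q$-Stability conditions}
For $s\in\CC$, we always put
\[r=\re s,\qquad \nu=(s-2)/2,\qquad \kappa=e^{\ii\pi\nu},\qquad d=1+\nu h,\]
and we assume that $r\ge2$. Let $V_s$ be the space of additive maps $Z\colon K_0(\D)\to\CC$ with $Z(E[\XX])=e^{\ii\pi s}Z(E)$. It has coordinates $Z_i$, defined by $Z(S_i)=Z_i$ for $i\in I_0$ and $Z(S_j)=\kappa Z_j$ for $j\in I_1$.

\begin{definition}
A \emph{$q$-stability condition} with parameter $s$ is a stability condition $(Z,\PP)$ on $\D$ in the sense of \cite{B1} such that $Z\in V_s$, $\PP(\phi)[\XX]=\PP(\phi+r)$, and each $\PP(\phi)$ has finite length. We write $\QStab_s$ for the set of these, and $\QStab$ for the disjoint union over all $s$.
\end{definition}

Ikeda and Qiu also impose a support property and a boundedness condition. We need no such assumption, since Theorem~\ref{thm:roots} leaves only finitely many stable objects up to shift.

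The group $G$ acts on $\QStab_s$, where $z\in\CC$ multiplies $Z$ by $e^{dz}$ and adds $\im(dz)/\pi$ to all phases. The \emph{gap} of a non-zero morphism $E\to F$ between semistable objects is $\phi(F)-\phi(E)$. We use two uniqueness statements for $\sigma,\sigma'$ with the same central charge.
\begin{itemize}
\item[(U1)] If each $\sigma$-stable object is $\sigma'$-semistable of the same phase, then $\sigma=\sigma'$.
\item[(U2)] If the two slicings are at distance less than $1$, then $\sigma=\sigma'$ \cite[Lemma 6.4]{B1}.
\end{itemize}

\begin{example}
Let $z\in\RR_{>0}^n$. Put $Z_i=z_i$, and give $S_i$ the phase $0$ for $i\in I_0$ and $\re\nu$ for $i\in I_1$. All non-invertible morphisms between shifts of simples then have gap $r/2$ or $r$, which is at least $1$. So in a filtration by such objects, adjacent factors in the wrong order have no extension and can be exchanged. This defines the \emph{standard} $q$-stability condition $\sigma_s(z)$, whose stable objects are the shifts of the $S_i$. In the topology of Section~\ref{sec:4}, the \emph{principal component} $\QStab_s^\circ$ is the one containing these points.
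\end{example}

\begin{example}\label{ex:two}
Let $s=2$. The objects $S_i[b(\XX-2)]$ generate a heart $\HH$, the category of finite-dimensional graded modules over the preprojective algebra. By \cite{B2}, there is an equivariant holomorphic map from $\wt U$ to the stability space of the $2$-reduction of $\D$, with central charge $Z_i=a_i$. Up to the action of $G$, each point in its image has the standard heart. Harder--Narasimhan filtrations of graded modules are graded, so these stability conditions pull back to $\D$. We obtain a $G$-equivariant map $\Phi_2\colon\wt U\to\QStab_2$, continuous for the distance between slicings, which is standard on $\mathsf C$.
\end{example}

\section{Stable objects and roots}\label{sec:3}

\subsection{Deformed completions}
Put $\eta=2-\XX$ and let $u$ be a central variable of degree $\eta$. For $\lambda\in\kk^I$, let $\Pi^\lambda$ be $\Pi[u]$ with the differential
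\[dt_i=e_i\textstyle\sum_a[a,a^*]e_i-\lambda_iue_i.\]
A \emph{family} is a dbg $\Pi^\lambda$-module $\wt E$ which is perfect over $\kk[u]$. Setting $u=0$ gives its \emph{special fibre} $E\in\D$. Setting $u=1$ and $\XX=2$ gives its \emph{generic fibre} $E_\lambda$. This is a module over a connective dg algebra whose $H^0$ is the deformed preprojective algebra of \cite{CBH}. The two fibres have the same dimension vector, and $E=0$ implies $\wt E=0$.

For families that are free of finite rank over $\kk[u]$, the standard bimodule resolution of a path algebra computes derived morphisms as the total complex of
\begin{equation}\label{eq:three}
\bigoplus_i\Hom_{\kk[u]}(\wt E_i,\wt F_i)\to\bigoplus_{i\sim j}\Hom_{\kk[u]}(\wt E_i,\wt F_j)\to\bigoplus_i\Hom_{\kk[u]}(\wt E_i,\wt F_i).
\end{equation}
Here the middle sum is over the arrows $a$ and $a^*$, and the last term is placed in degree $\XX$. We record three standard consequences.
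\begin{itemize}
\item[(F1)] The $\kk[u]$-module $H=\Hom^\bullet(\wt E,\wt F)$ is finitely generated, and $H/(u-1)H$ consists of the morphisms between the generic fibres. The quotient $H/uH$ embeds into $\Hom^\bullet(E,F)$. A non-zero element of $H^\delta$ killed by $u$ gives a non-zero element of $\Hom^{\delta+\eta-1}(E,F)$.
\item[(F2)] For $\wt F=\wt E$, each $\mu\in\kk^I$ is a cocycle $\omega_\mu$ of degree $\XX$ in the last term. The supertrace on that term kills coboundaries and sends $\omega_\mu$ to $\mu\cdot\udim E$.
\item[(F3)] Represent $E\in\D$ by a finite-dimensional module, using homotopy transfer, and deform its structure maps order by order in $u$. The obstruction at order $k$ lies in $\Hom^{2-k\eta}(E,E)$, which is dual to $\Hom^{(k-1)\eta}(E,E)$. At order one it is $\pm\omega_\lambda$. For degree reasons, only finitely many orders occur.
\end{itemize}

The dimension vector of a simple module over the deformed preprojective algebra is a positive root orthogonal to $\lambda$ \cite[Theorem 1.2]{CB}. So if no root is orthogonal to $\lambda$, all generic fibres vanish.

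Suppose that $\pm\alpha$ are the only roots orthogonal to $\lambda$. By \eqref{eq:three}, the Euler form of two simple modules is $(\alpha,\alpha)=2$. Together with $2$-Calabi--Yau duality, this shows that there is at most one simple module and that it is $2$-spherical. By \cite{KYZ}, it generates a category equivalent to $\pvd\kk[t]$ with $|t|=-1$. The indecomposable objects of this category are the shifts of $T_l=\kk[t]/(t^l)$ for $l\ge1$. The dimension vector of $T_l$ is $\alpha$ for odd $l$ and $0$ for even $l$. The space $\Hom(T_l,T_l[2])$ is a line, and the cone of a generator is the sum of a shift of $T_{l-1}$ and a shift of $T_{l+1}$.

\subsection{The finiteness theorem}

\begin{theorem}\label{thm:roots}
Let $r\ge2$ and let $\Sigma$ be a set of bricks of $\D$, closed under shifts. Let $\phi\colon\Sigma\to\RR$ satisfy $\phi(E[a+b\XX])=\phi(E)+a+br$. Assume one of the following.
\begin{itemize}
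\item[(a)] $\Hom(E,F)=0$ whenever $\phi(E)\ge\phi(F)$ and $E\not\cong F$.
\item[(b)] For some $\epsilon$ with $0\le\epsilon<\min\{1,(r-2)/2\}$, we have $\Hom(E,F)=0$ whenever $\phi(E)>\phi(F)+\epsilon$.
\end{itemize}
Then $\udim E$ is a root for each $E\in\Sigma$, and $\pm\udim E$ determines $E$ up to shift. In particular, $\Sigma$ has at most $m$ objects up to shift.
\end{theorem}

\begin{proof}
For $r>2$, condition (a) implies (b), so we use (a) only for $r=2$. In both cases, each $E\in\Sigma$ satisfies
\begin{equation}\label{eq:van}
\Hom^{k\eta}(E,E)=0=\Hom^{k\eta-1}(E,E)\qquad(k\ge1).
\end{equation}

\emph{Step 1: lifting.} Let $\lambda\cdot\udim E=0$. The space $\Hom^\XX(E,E)$ is a line, on which the supertrace is the non-zero Calabi--Yau trace. So $E$ is the special fibre of a family $\wt E$, by (F2), (F3) and \eqref{eq:van}. If $u^k$ killed the identity of $\wt E$, with $k\ge1$ minimal, then (F1) would give a non-zero element of $\Hom^{k\eta-1}(E,E)$. Hence $E_\lambda\neq0$.

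Thus every $\lambda$ orthogonal to $\udim E$ is orthogonal to a root. It follows that $\udim E$ is a non-zero multiple of a root $\alpha$. From now on, we fix $\lambda$ orthogonal to $\pm\alpha$ and to no other root.

\emph{Step 2: idempotents.} Let $\wt M$ be a family with $\Hom^{k\eta}(M,M)=0$ for all $k\ge1$. By (F1), the map $\End(\wt M)\to\End(M_\lambda)$ is a surjection of finite-dimensional algebras. So every decomposition of $M_\lambda$ comes from one of $\wt M$.

Since $E$ is indecomposable, so is $\wt E$. Hence $E_\lambda$ is a shift of some $T_l$. The number $l$ is odd because $\udim E\ne0$, and therefore $\udim E=\pm\alpha$.

\emph{Step 3: $l=1$.} Suppose that $l\ge3$. If $r=2$, the endomorphism $t$ of $T_l$ gives a non-zero element of $\Hom^{k\eta-1}(E,E)$ for some $k\in\ZZ$, contrary to (a).

If $r>2$, choose $j\ge1$ with $|r-1-j(r-2)|\le(r-2)/2$, and choose $\mu$ with $\mu\cdot\alpha\neq0$. Form the triangle
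\[\wt E[\XX-1+j\eta]\longrightarrow\wt M\longrightarrow\wt E\xrightarrow{\;u^j\omega_\mu\;}\wt E[\XX+j\eta].\]
The special fibre is $M=E\oplus E[\XX-1+j\eta]$. By (b) and the choice of $j$, Step 2 applies to it. By (F2), the class $\omega_\mu$ is non-zero on $E_\lambda$, so $M_\lambda$ is a sum of shifts of $T_{l-1}$ and $T_{l+1}$. Hence $\wt M$ is the sum of two non-zero families with dimension vector $0$. By the Krull--Schmidt property, their special fibres are shifts of $E$. This is a contradiction.

\emph{Step 4: uniqueness.} Let $F\in\Sigma$ have dimension vector $\pm\alpha$. Then $E_\lambda$ and $F_\lambda$ are isomorphic up to shift. Choose homogeneous elements $f\in\Hom^\bullet(\wt E,\wt F)$ and $g\in\Hom^\bullet(\wt F,\wt E)$ which are generically invertible and not divisible by $u$. After shifting $F$, we may assume that $f$ has degree $0$. Then $g$ has degree $k\eta$ for some $k\in\ZZ$. No power of $gf$ vanishes, so finite generation forces $k\ge0$.

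By (F1), we obtain non-zero morphisms $E\to F$ and $F\to E[k\eta]$. In case (a), they force $\phi(E)=\phi(F)$ and then $E\cong F$. In case (b), they give $k(r-2)\le2\epsilon$, so $k=0$. Then $gf$ is a non-nilpotent element of the local algebra $\End(\wt E)$, hence invertible, and again $E\cong F$.
\end{proof}

The stable objects of a $q$-stability condition satisfy (a). This proves Theorem~\ref{thm:B}.

\section{Deforming the Calabi--Yau dimension}\label{sec:4}

\subsection{The total space}
Let $(\A_\theta)_{\theta\in\RR}$ be a slicing of $\D$ by abelian categories of finite length, with $\A_\theta[\XX]=\A_{\theta+r_0}$ for some $r_0$. Assume that there are finitely many simple objects up to shift. Call $E\in\A_\theta$ \emph{short} if it has length at most $2^{m+1}$ and its composition factors span a connected subgraph of the $\Ext^1$-quiver. Up to shift, short objects have only finitely many lists of composition factors.

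Let $\re s\ge2$ and $Z\in V_s$. Suppose that each simple $S$ is given a phase $\phi(S)$, with $Z(S)\in\RR_{>0}e^{\ii\pi\phi(S)}$ and $\phi(S[a+b\XX])=\phi(S)+a+br$. We assume that
\begin{itemize}
\item[(i)] the phases of the composition factors of any short object lie in an interval of length less than $1$.
\end{itemize}
Then $Z$ determines a phase for every non-zero subquotient of a short object, so $Z$-stability of short objects makes sense. We also assume that
\begin{itemize}
\item[(ii)] if $E\in\A_\theta$ and $F\in\A_{\theta'}$ are short, with $\theta<\theta'$ and $\Hom(E,F\oplus F[1])\ne0$, then $\phi(E)<\phi(F)$.
\end{itemize}

\begin{lemma}\label{lem:refine}
There is a $q$-stability condition with parameter $s$ and central charge $Z$ whose stable objects are the short $Z$-stable objects, with the above phases.
\end{lemma}

\begin{proof}
The short $Z$-stable objects satisfy condition (a) of Theorem~\ref{thm:roots}. Within one $\A_\theta$ this is the usual argument with the image of a morphism, and otherwise it follows from (ii). So at most $m$ different lengths occur among them. Hence there is $\ell\in\{1,2,4,\dots,2^m\}$ such that none has length in $(\ell,2\ell]$. Let $\Sigma$ consist of those of length at most $\ell$.

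An object $X\in\A_\theta$ has filtrations with factors in $\Sigma$, for instance its composition series. Only finitely many sequences of phases occur. Choose a filtration whose sequence, starting from the subobject, is lexicographically maximal. Suppose that two adjacent factors are in the wrong order. If their extension splits, exchange them. Otherwise it is short, and the stable factors of its Harder--Narasimhan filtration have length at most $2\ell$, so they lie in $\Sigma$. Either way the sequence increases, a contradiction.

For general $X\in\D$, refine its filtration by the $\A_\theta$ in this way. Then sort the factors by exchanging neighbours that are in the wrong order. Each such pair comes from two different $\A_\theta$ and is still in its original order, so its extension splits by (ii).

Thus $\Sigma$ is the set of stable objects of a $q$-stability condition. Any short $Z$-stable object receives a non-zero map from its first factor and has one to its last factor. By condition (a), it lies in $\Sigma$.
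\end{proof}

\begin{theorem}\label{thm:manifold}
The set $\QStab$ has a Hausdorff topology for which
\[\QStab\longrightarrow\CC^n\times\{\re s\ge2\},\qquad\sigma\mapsto(Z_1,\dots,Z_n,s),\]
is a local homeomorphism. The group $G$ acts continuously, stability of an object is an open condition, and Lemma~\ref{lem:refine} gives continuous families. Near any point, only finitely many objects up to shift are ever stable.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:roots}, we can take for $\A$ the slicing of any $\sigma_0\in\QStab$. Up to shift, (i) and (ii) amount to finitely many strict inequalities, and these hold at $\sigma_0$. So Lemma~\ref{lem:refine} defines a local section through $\sigma_0$. We take the images of such sections as a basis of the topology.

We must check that they are compatible. Let $\sigma$ be obtained by the lemma from any $\A$ and $(Z,s)$, and let $(Z',s')$ be close to $(Z,s)$. A short $Z'$-stable object of $\A_\theta$ is $Z$-semistable, so it lies in a slice of $\sigma$. It is short and $Z'$-stable there as well. By (U1), applying the lemma to $\A$ or to the slicing of $\sigma$ gives the same result.

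By construction, the extreme phases $\phi^\pm(X)$ of each object $X$ are continuous. Together with $(Z,s)$ they separate points, so the topology is Hausdorff. The remaining claims follow from the construction.
\end{proof}

By (U2), the induced topology on $\QStab_s$ is Bridgeland's. By (U1), the standard condition $\sigma_s(z)$ is continuous in $(z,s)$.

\subsection{The norm}
For $\sigma\in\QStab_s$ and $\xi\in V_s$, put
\[\|\xi\|_\sigma=\max\{|\xi(E)|/|Z(E)| : E\text{ is $\sigma$-stable}\}.\]
The ratio is invariant under shifts, so the maximum is attained. Under a small deformation, stable objects stay stable, and new ones are short extensions of old ones of equal phase. This has three consequences.
\begin{itemize}
\item The norm is continuous on $\QStab$.
\item For fixed $s$, the function $\log\|\xi\|_\sigma$ is plurisubharmonic in $(\sigma,\xi)$. Indeed, at each point it is touched from below by some $\log|\xi(E)/Z(E)|$.
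\item Along a smooth path in $\QStab_s$, the functions $\log\|\xi\|_\sigma$ and $\pi\phi^\pm(X)$ vary with speed at most $\|\dot Z\|_\sigma$.
\end{itemize}

\begin{proposition}\label{prop:complete}
Let $r>2$. A path $(\sigma_\tau)_{0\le\tau<1}$ in $\QStab_s$ with $\|\dot Z\|$ bounded converges as $\tau\to1$.
\end{proposition}

\begin{proof}
For $\tau_0$ near $1$, the objects that are stable for some $\tau\ge\tau_0$ satisfy condition (b) of Theorem~\ref{thm:roots}, with $\phi=\phi^+_{\tau_0}$. So there are finitely many up to shift. Choose $\tau_k\to1$ along which the set $\Sigma$ of stable objects is constant. We may also assume that the order of the phases is constant for each pair in $\Sigma$ with non-zero $\Ext^1$.

The phases of the objects of $\Sigma$ converge, and their central charges have non-zero limits. Let $\PP(\phi)$ be the extension closure of those with limit phase $\phi$. A filtration by stable factors at $\tau_1$ can be sorted for the limit phases, since a pair that has to be exchanged has no extension. So we obtain a stability condition. It remains to show that the abelian category $\PP(\phi)$ has finite length; convergence then follows from (U2).

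A non-zero $X\in\PP(\phi)$ has a subobject in $\Sigma$, and only finitely many objects of $\Sigma$ map non-trivially to $X$. Such a subobject of least mass is simple. So if $X$ has infinite length, it has subobjects of arbitrarily large finite length. Their masses are bounded, so infinitely many simples $S$ occur in them.

For each such $S$, take a finite length subobject of $X$ with simple top $S$. It has a quotient with simple socle $F$, where $F$ embeds in $X$. An object of minimal length with top $S$ and socle $F$ is a brick. There are only finitely many choices for $F$, so we obtain infinitely many semistable bricks up to shift. This contradicts Theorem~\ref{thm:roots}(b).
\end{proof}

\subsection{Rotating a light simple}
Let $n$ label a leaf of the Dynkin diagram, with neighbour $j$. For $\epsilon>0$, let $\mathcal R_s$ be the convex set of vectors $(\log Z_k)$ with
\[|\arg Z_k|<\epsilon\ \ (k\ne n),\qquad|Z_n|<\epsilon|Z_j|,\qquad|\arg Z_n|<\pi(r/2-1/4).\]

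\begin{lemma}\label{lem:model}
Let $\re s_0>2$ or $s_0=2$. Let $\epsilon$ be small and $s$ close to $s_0$, with $s$ real in the second case. The standard conditions extend to a section over $\mathcal R_s$, continuous in $s$, on which $\|\xi\|\le C\max_k|\xi_k/Z_k|$.
\end{lemma}

\begin{proof}
If $s_0=2$, apply Lemma~\ref{lem:refine} to the slicing $\A_\theta=\HH[\theta]$, $\theta\in\ZZ$. The simples of $\HH$ within a bounded range of Adams degrees have phases in an interval of length $0.9$. This gives (i), (ii) and the estimate.

If $\re s_0>2$, lift segments starting at a fixed standard point. Only shifts of simples are stable until $\arg Z_n-\arg Z_j$ reaches $\pm\pi(r/2-1)$, which happens at most once. At that moment one morphism between shifts of $S_n$ and $S_j$ has gap $1$. Afterwards its cone $E$, a shift of $\tw_n^{\pm1}S_j$, is stable too.

From then on, the gaps are as follows. Between $S_n$ and either $S_j$ or $E$, they lie in $(0,1)\cup(r-1,r)$. Between $S_j$ and $E$, they are close to $0$ or $r$. The remaining gaps between different objects are close to $r/2$. None equals $1$, so the set of stable objects does not change again. The estimate holds because $|Z_n/Z_j|$ is small, and the segments lift by Proposition~\ref{prop:complete}.
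\end{proof}

\section{Twisted periods}\label{sec:5}

\subsection{The Dunkl system}
For $x\in U$ and $v,w\in\hs$, put
\[v\star w=\sum_{\alpha>0}\frac{\alpha(v)\alpha(w)}{\alpha(x)}\,\alpha^\vee,\qquad|v|_x=\max_\alpha\Big|\frac{\alpha(v)}{\alpha(x)}\Big|.\]
The norms $|\cdot|_x$ define a complete $G$-invariant metric on $\wt U$. A \emph{twisted period} is a holomorphic function $p$ on $\wt U$, homogeneous of degree $d$, such that
\begin{equation}\label{eq:dunkl}
\partial_v\partial_wp=\nu\,\partial_{v\star w}\,p\qquad\text{for all }v,w\in\hs.
\end{equation}
This is the equation for flat functions of the Dunkl connection, which is flat and torsion-free, cf.~\cite{Du,CHL}. Since $d\neq0$, twisted periods form an $n$-dimensional space $\mathcal L$, and $p\mapsto dp_x$ is an isomorphism for each $x$.

\begin{lemma}\label{lem:bounded}
We have $|v\star w|_x\le C|v|_x|w|_x$ on $U$.
\end{lemma}

\begin{proof}
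Put $f(\alpha)=\alpha(v)\alpha(w)/\alpha(x)$. For a root $\beta$, the number $\beta(v\star w)$ is $2f(\beta)$ plus a sum of terms $f(\alpha)-f(\alpha')$ with $\alpha-\alpha'=\beta$. Each such term equals
\[\beta(v)\frac{\alpha(w)}{\alpha(x)}+\frac{\alpha'(v)}{\alpha'(x)}\Big(\beta(w)-\beta(x)\frac{\alpha(w)}{\alpha(x)}\Big),\]
whose modulus is at most $3|\beta(x)|\,|v|_x|w|_x$.
\end{proof}

Near a generic point of the wall $a_i=0$, the system descends to the quotient by the reflection $s_i$. There it is logarithmic, with exponents $(s-1)/2,0,\dots,0$. By the Frobenius method, $\mathcal L$ has a basis of the form
\begin{equation}\label{eq:wall}
Z_i=a_i^{s-1}g,\qquad f_k+c_kZ_i\log a_i\quad(1\le k<n).
\end{equation}
Here $g$ and the $f_k$ are holomorphic and $s_i$-invariant, $g$ is a unit, and the $f_k$ restrict to coordinates on the wall. The constants $c_k$ vanish unless $(s-1)/2\in\ZZ$. This defines $Z_i$ up to a scalar.

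Let $\rho\in\mathsf C$. Along $x+\tau\rho$ with $x\in\mathsf C$, the gradient of a twisted period satisfies a linear equation whose matrix is $\nu$ times a real positive semi-definite matrix. So its length does not decrease with $\tau$. Hence gradients are bounded on bounded subsets of $\mathsf C$, and there
\begin{equation}\label{eq:lip}
|Z_i|\le Ca_i.
\end{equation}

\subsection{The central charge}
The next lemma is a form of Givental's twisted Picard--Lefschetz formula \cite{Gi}. We include a proof because we need it for all $s$, including the resonant values. Put $(M_ip)(x)=p(\beta_ix)$.

\begin{lemma}\label{lem:marking}
The $Z_i$ form a basis of $\mathcal L$. They can be normalized holomorphically in $s$, with $Z_i=a_i$ at $s=2$, so that
\[M_iZ_i=-\kappa^2Z_i,\qquad M_iZ_j=Z_j+\kappa Z_i\ \ (j\sim i),\qquad M_iZ_j=Z_j\ \text{ otherwise}.\]
\end{lemma}

\begin{proof}
By \eqref{eq:wall}, the first formula holds and $M_iZ_j=Z_j+b_{ij}Z_i$ for some $b_{ij}$. The operators $M_i$ depend holomorphically on $s$, and at $s=2$ they are the simple reflections.

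For $s$ near $2$, the braid relations give $\operatorname{tr}\,(M_i-1)(M_j-1)=\kappa^2$ for adjacent vertices, and $(M_i-1)(M_j-1)=0$ for distinct non-adjacent ones. By analytic continuation, these identities hold for all $s$. The first says that $b_{ij}b_{ji}=\kappa^2$, so the image of $M_j-1$ is $\CC Z_j$. The second then gives $b_{ij}=0$ for non-adjacent vertices. As the diagram is a tree, we can rescale so that $b_{ij}=\kappa$ on all edges.

Let $\ell$ be a linear form on $\mathcal L$ that kills all $Z_i$. It is invariant under the $M_i$. So the equations $\partial_vp=\ell(p)$ define a $W$-invariant vector field $v$ on $U$, whose coefficients are homogeneous of degree $-\nu h$. By \eqref{eq:wall}, it extends holomorphically across the generic points of the mirrors, hence to $\hs$. Since $\re\nu\ge0$, it is constant, and being invariant it is zero. So $\ell=0$.
\end{proof}

We regard $Z=(Z_i)$ as a map $\wt U\to V_s$, the \emph{twisted period map}. It is a local biholomorphism. The formulas of the lemma are exactly those for $Z\mapsto Z\circ\tw_i^{-1}$, so this map is $G$-equivariant.

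\subsection{Corners}
Fix an ordering $o$ of $I=\{1,\dots,n\}$. Let $K_k$ be the connected component of $k$ in the subdiagram on $\{k,\dots,n\}$, and write $k\preceq i$ if $i\in K_k$. Following \cite{DP}, define coordinates $y_k$ by $a_i=\prod_{k\preceq i}y_k$.

A positive root whose support starts at $k$ is $a_k$ times a polynomial in $y$ with non-negative coefficients and positive constant term. So $|\cdot|_x$ is equivalent to $\max_k|d\log y_k|$ in two situations: when $y_2,\dots,y_n$ are small, and when they lie in $(0,1]$.

Put $d_k=1+\nu h_k$, where $h_k$ is the Coxeter number of $K_k$. Note that $\re d_k>0$. Put $w_k=-d_k\log y_k$, with the branches that are real on $\mathsf C$. Let $\Lambda(T,B)\subset\wt U$ be the region
\[\re w_k\ge T,\quad|\im w_k|\le B\qquad(k\ge2).\]

\begin{lemma}\label{lem:corner}
Fix $B$ and let $T$ be large. On $\Lambda(T,B)$ we have, locally uniformly in $s$,
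\[\log Z_i=\gamma_i(s)-\sum_{k\preceq i}w_k+O\Big(\sum_{k\ge2}e^{-c\re w_k}\Big).\]
Here $\gamma_i$ is continuous with $\gamma_i(2)=0$. The derivatives of the error term satisfy the same bound.
\end{lemma}

\begin{proof}
For $p\in\mathcal L$, put $Y=(a_j\,\partial p/\partial a_j)_j$. Then $y_k\partial_{y_k}Y=A_kY$, where $A_k$ is holomorphic near $y=0$ by Lemma~\ref{lem:bounded}.

We compute $A_k$ on $y_k=0$ from \eqref{eq:dunkl}, using that $\sum\alpha\otimes\alpha^\vee$, summed over the positive roots of $K_k$, is $h_k$ times the projection onto their span. We find that $(A_kY)_j=d_kY_j$ for $j\in K_k$, and that the other components involve only the $Y_j$ with $j\in K_k$. So $A_k=d_kP_k$ there, with $P_k$ idempotent, and
\[\partial Y/\partial w_k=-(P_k+O(y_k))Y.\]
In our region $y_k$ decays exponentially with $\re w_k$. Hence, as $\re w_k$ increases, $Y$ stays bounded by a constant times its initial value and converges exponentially.

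Now let $p=Z_i$ and $k\preceq i$. By \eqref{eq:lip}, the limit of $Z_i$ as $y_k\to0^+$ vanishes identically, and hence so does that of $Y$. By the Frobenius method, $y_k^{-d_k}Y$ is then holomorphic at $y_k=0$. The maximum principle and the Schwarz lemma give the same boundedness and convergence for $e^{w_k}Y$.

Put $f_i=\prod_{k\preceq i}e^{-w_k}$. Moving one coordinate at a time, we find that $Y/f_i$ converges at the stated rate. By Euler's identity, $Z_i/f_i$ converges at that rate to a constant $c_i(s)$. By Cauchy's estimates, its derivatives tend to zero at the same rate.

It remains to see that $c_i\ne0$. Taking traces in \eqref{eq:dunkl} shows that $\det(a_j\,\partial Z_i/\partial a_j)$ is a non-zero multiple of $\prod_ja_j\prod_{\alpha>0}\alpha^{2\nu}$. This is a unit times $\prod_ky_k^{|K_k|d_k}=\prod_if_i$. So no $c_i$ vanishes, and we put $\gamma_i=\log c_i$.
\end{proof}

Let $\mathbf t=(0,t_2,\dots,t_n)$ with all $t_k$ real and large for $k\ge2$. By the lemma and the inverse function theorem, there is a point $x_o(\mathbf t,s)$, continuous in $(\mathbf t,s)$, at which $w=\mathbf t+O(1)$ and $\log Z_i=-\sum_{k\preceq i}t_k$. We call these the \emph{corner points}. At a corner point all $Z_i$ are positive, and
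\begin{equation}\label{eq:cornerbound}
\max_i|\partial_vZ_i/Z_i|\ge c\,|v|_x.
\end{equation}

\section{Stability conditions versus twisted periods}\label{sec:6}

A \emph{lift} is a continuous map from a subset of $\wt U$ to $\QStab_s$ whose central charge is the twisted period map. Two lifts on a connected set that agree at one point are equal. By a lift over a subset of $U$, we mean a lift on its preimage that is equivariant for the pure braid group. For a lift $\Phi$, put
\[L(x)=\max\{\|\partial_vZ\|_{\Phi(x)} : |v|_x=1\}.\]
We call $\Phi$ \emph{tame} if $L$ is bounded. In the next two subsections, $s$ is fixed with $r>2$.

\subsection{A priori estimates}

\begin{lemma}\label{lem:apriori}
\begin{itemize}
\item[(a)] For each $L_0$ there is $\rho>0$ with the following property. A lift at a point $x$ with $L(x)\le L_0$ extends to the ball $\{x+v:|v|_x<\rho\}$, and $L\le2L_0$ there.
\item[(b)] A lift defined on all of $\wt U$ satisfies $L\le C$, where $C$ is locally uniform in $s$.
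\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:dunkl} and Lemma~\ref{lem:bounded}, the function $L$ varies with speed at most $L^2+CL$ along paths of unit speed. So (a) follows from Proposition~\ref{prop:complete}.

For (b), choose $v$ with $|v|_x=1$ and a stable object $E$ such that $\psi=\partial_vZ(E)/Z(E)$ equals $-L(x)$ at $x$. The object $E$ stays stable near $x$, and
\[\partial_v\psi=\partial_v^2Z(E)/Z(E)-\psi^2.\]
The first term has modulus at most $CL$. Hence $L(x+\tau v)\ge L+\tau(L^2-C'L)+o(\tau)$ for small $\tau>0$, with $C'=C+1$. So wherever $L>2C'$, the positive continuous function $1/L$ decreases at rate at least $1/2$ in some direction.

If there were such a point, Ekeland's variational principle \cite{Ek} on the complete space $\wt U$ would give a point with $L>2C'$ at which $1/L$ decreases at rate at most $1/4$ in every direction. Therefore $L\le2C'$.
\end{proof}

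\subsection{Extension along discs}
An \emph{admissible disc} is a set $D=\{x+\zeta v:|\zeta|\le1\}\subset\hs$ whose boundary lies in $U$ and which contains no point of two different mirrors.

\begin{lemma}\label{lem:discs}
Let $(D_\tau)_{0\le\tau\le1}$ be a continuous family of admissible discs, with a continuous family of lifts over the circles $\partial D_\tau$. Suppose that the lift for $\tau=0$ extends tamely over $D_0\cap U$. Then the same holds for every $\tau$.
\end{lemma}

\begin{proof}
Let $\theta_1,\dots,\theta_n$ be the gradients of basic invariants of $W$. They are tangent to the mirrors, and their determinant is a multiple of $\prod_{\alpha>0}\alpha$. So on the union of the discs, $L$ is equivalent to $L'=\max_k\|\partial_{\theta_k}Z\|$.

For a tame lift over $D_\tau\cap U$, the function $\log L'$ is subharmonic and bounded above. Hence
\begin{equation}\label{eq:max}
L'\le\max\nolimits_{\partial D_\tau}L'.
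\end{equation}
Thus $L\le L_0$, with $L_0$ independent of $\tau$. Let $\rho$ be given by Lemma~\ref{lem:apriori}(a).

For $\tau'$ near $\tau$, choose a diffeomorphism of the $\zeta$-disc which is $C^1$-close to the identity, fixes the boundary, and carries the punctures of $D_\tau$ to those of $D_{\tau'}$. The induced map $D_\tau\cap U\to D_{\tau'}\cap U$ changes each root by a factor uniformly close to $1$. So it moves each point within its ball of radius $\rho$, and the tame lift can be transported to $D_{\tau'}$. The step size is uniform in $\tau$, which proves the lemma.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{prop:exist}
For each $s$ with $r>2$, there is a unique $G$-equivariant lift $\Phi_s$ on $\wt U$ which is standard at the corner points of every ordering.
\end{proposition}

\begin{proof}
Uniqueness is clear. Join $2$ to $s$ by a real segment followed by a vertical one. By Example~\ref{ex:two}, such a lift exists at $2$. We show that the set of parameters on this path for which one exists is closed and open.

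\emph{Closedness.} Let $s_k\to s_0$ with $\re s_0>2$, and suppose that the $\Phi_{s_k}$ exist. For the parameter $s_0$, start with the standard condition at a corner point and continue it along a smooth path in $\wt U$. On any compact initial segment on which the lift exists, it deforms to nearby parameters by Theorem~\ref{thm:manifold}. For large $k$, this deformation is $\Phi_{s_k}$, because of the normalization.

By Lemma~\ref{lem:apriori}(b) and continuity of the norm, $L$ is bounded along the lift. So the whole path lifts. As $\wt U$ is simply connected, we obtain $\Phi_{s_0}$. It is the pointwise limit of the $\Phi_{s_k}$, so it is equivariant and standard at the corner points.

\emph{Openness.} Suppose that $\Phi_{s_0}$ exists. Let $N\subset U$ be connected, open, invariant under $W\times\CC^*$, and relatively compact in $U$ modulo $\CC^*$. By Theorem~\ref{thm:manifold} and compactness, $\Phi_{s_0}$ deforms to a $G$-equivariant lift $\Phi_s$ over $N$, for $s$ close to $s_0$. We take $N$ so large that it contains corner points of all orderings and the compact sets used below. We now extend $\Phi_s$ in three steps.

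First, order the vertices so that $n$ is a leaf. By Lemma~\ref{lem:corner}, the map $\log Z$ sends the following convex region into $\mathcal R_s$: all $\re w_k$ with $k\ge2$ are large, the $\im w_k$ with $k<n$ are close to their values at the corner points, and $\im w_n$ is within $\pi(r/2-1/3)$ of its value there. Lemma~\ref{lem:model} gives a tame lift on this region, continuous in $s$. For $s=s_0$ it equals $\Phi_{s_0}$, by the normalization.

Take a small disc $D=\{x_0+\zeta a_n^\vee\}$, where $x_0$ is a point of the mirror $a_n=0$ approached by this region. On $D$ we have $w_n=-(s-1)\log\zeta+\text{const}+O(\zeta)$, and $\beta_n$ adds $\ii\pi$ to $\log\zeta$. Since $r-1<2(r/2-1/3)$, the region contains a spiral sector of $D$ which is a fundamental domain for $\beta_n$.

By continuity in $s$, the lift on this sector agrees with $\Phi_s$ on its boundary arc. So $\tw_n$ matches the two sides of the sector at their endpoints, and hence everywhere. Thus $\Phi_s$ extends tamely over $D\cap U$.

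Second, fix $p\in N$ and a complement $\hs'$ of $\CC p$. For $v\in\hs'$, let
\[D_v=\{v+\zeta p:|\zeta|\le R(1+|v|)\},\]
with $R$ so large that every $\partial D_v$ lies in $N$. This disc is admissible for $v$ outside a finite union of hyperplanes. Fix one such $v_0$. All mirrors are conjugate under $W$, and the generic locus of a mirror is connected. So a small disc around any puncture of $D_{v_0}$ can be joined to a translate of $D$ through admissible discs, whose boundaries we may assume to lie in $N$. By Lemma~\ref{lem:discs}, the lift $\Phi_s$ extends tamely over $D_{v_0}\cap U$.

Third, the same lemma extends $\Phi_s$ over every admissible $D_v$, and its proof shows that the extension is continuous in $v$. This defines $\Phi_s$ over the complement of finitely many hyperplanes in $U$. By \eqref{eq:max}, the function $L$ is locally bounded near these hyperplanes. They do not disconnect a ball, so Lemma~\ref{lem:apriori}(a) extends $\Phi_s$ across them. Equivariance and the normalization hold over $N$, hence everywhere.
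\end{proof}

\subsection{Bijectivity}

\begin{proposition}\label{prop:cover}
We have $c|v|_x\le\|\partial_vZ\|_{\Phi_s(x)}\le C|v|_x$ on $\wt U$. Consequently, $\Phi_s$ is a covering of $\QStab_s^\circ$.
\end{proposition}

\begin{proof}
The upper bound is Lemma~\ref{lem:apriori}(b). The lower bound holds at the corner points by \eqref{eq:cornerbound}. Transport $v$ along a path of length $\ell$ so that $\partial_vZ$ stays constant. By Lemma~\ref{lem:bounded} and the upper bound, both norms change by a factor of at most $e^{C\ell}$. So it suffices to show that every $x\in U$ is within bounded distance of a corner point, up to the action of $W\times\CC^*$.

After multiplying $x$ by a scalar, we have $|\re\alpha(x)|\ge c|\alpha(x)|$ for all roots. Shrinking $\im x$ to zero is then a path of bounded length. After applying $W$ and choosing an ordering, we have $a_1\ge\dots\ge a_n>0$, so that $0<y_k\le1$ for $k\ge2$. Multiply these $y_k$ by a fixed small constant. At a corner point, $\log|y_k|=-t_k\re(1/d_k)+O(1)$. So we reach one by changing the moduli of the $y_k$ by bounded factors and their arguments by at most $\pi$.

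Since $\wt U$ is complete, the lower bound shows that paths in $\QStab_s^\circ$ lift along the local biholomorphism $\Phi_s$. Hence it is a covering.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As in the proof of closedness, $\Phi_s$ is continuous in $s$. It is therefore holomorphic in $s$, since its central charge is. It remains to show that the deck group $\Gamma$ of $\Phi_s$ is trivial. This group commutes with $\CC$, and it acts by uniformly bi-Lipschitz biholomorphisms by Proposition~\ref{prop:cover}. Fix a corner point $x$.

We claim that the orbit $\Gamma x$ is relatively compact modulo $G$. Otherwise there are $\gamma_k\in\Gamma$ such that the images $x_k\in U$ of $\gamma_kx$, rescaled to length one, converge to a point $x_\infty$ of a mirror. Let $\pi$ be the orthogonal projection onto the span of the coroots $\alpha^\vee$ with $\alpha(x_\infty)=0$. The discs
\[\zeta\mapsto x_k+(e^\zeta-1)\pi x_k\]
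lie in $U$ for $|\zeta|<R_k$, where $R_k\to\infty$. Along them, the roots vanishing at $x_\infty$ are multiplied by $e^\zeta$, and the others are almost constant. So their derivatives at $0$ stay away from the Euler direction.

Lift these discs to $\wt U$ and apply $\gamma_k^{-1}$. We obtain discs of radius $R_k$ through $x$ with the same property. So for some adjacent $i,j$, the function $a_i/a_j$ has derivative bounded away from zero at the centre of infinitely many of them. It omits the values $0$ and $-1$, and its value at the centre is fixed. This contradicts Landau's theorem, and the claim follows.

Suppose now that $\Gamma$ is infinite. By the claim, there are distinct $\gamma_k$ with $\gamma_kx=g_kx_k'$ modulo $\CC$, where $g_k\in\Br$ and $x_k'$ converges in $\wt U$. The objects $g_k^{-1}S_i$ are stable for $\Phi_s(x_k')$. By the last statement of Theorem~\ref{thm:manifold}, we may assume that they are independent of $k$ up to shift. Then $g_kg_1^{-1}$ preserves each $S_i$ up to shift. So it commutes with each $\tw_i$ on objects, and by \eqref{eq:faithful} it is central.

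The centre of $\Br$ is cyclic and contains the full twist \cite{De}, so it acts on $\wt U/\CC$ through a finite group. Hence a subsequence of the $\gamma_kx$ converges in $\wt U/\CC$. This is impossible, because $\wt U/\CC\to\QStab_s^\circ/\CC$ is a covering with group $\Gamma$.

So $\Gamma$ is finite. It acts freely on the manifold $\wt U$, which is contractible by Deligne's theorem \cite{De}. Hence $\Gamma$ is trivial.
\end{proof}

\end{document}
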